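\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\bu}{\mathbf u}
\newcommand{\bb}{\mathbf b}
\newcommand{\te}{\theta}
\newcommand{\ka}{\kappa}
\newcommand{\Om}{\Omega}
\newcommand{\La}{\Lambda}
\newcommand{\cL}{\mathcal L}

\begin{document}
\title{Global Classical Solutions of the Full Compressible Navier-Stokes
Equations with Density-Dependent Viscosity and Large Spherically
Symmetric Data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Navier-Stokes equations for a viscous and heat-conducting polytropic
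ideal gas are studied in a two- or three-dimensional ball, center
included. The viscosity is proportional to the density, as in the viscous
Saint-Venant system, and the heat conductivity grows like $\te^\beta$ at
high temperature.

It is proved that, for every $\beta>1$ and every adiabatic exponent,
spherically symmetric data of arbitrary size with positive density and
temperature generate a unique global classical solution. Thus the gas
neither implodes nor forms a vacuum in finite time. For this viscosity,
such results were known only for flows without heat conduction. The proof
follows the Bresch-Desjardins effective velocity along particle paths,
after correcting it by the heat content of material balls. The remaining
error is quadratic in the temperature gradient and singular at the center.
It is controlled by a Lyapunov functional of Sturm-Zelenyak type.
\end{abstract}

\section{Introduction}

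A viscous and heat-conducting polytropic ideal gas is governed by
\begin{equation}\label{ns}
\begin{cases}
\rho_t+\dv(\rho\bu)=0,\\
(\rho\bu)_t+\dv(\rho\bu\otimes\bu)+\nabla P
 =\dv(2\mu D(\bu))+\nabla(\xi\dv\bu),\\
c_v\rho(\te_t+\bu\cdot\nabla\te)+P\dv\bu
 =\dv(\ka\nabla\te)+2\mu|D(\bu)|^2+\xi(\dv\bu)^2 .
\end{cases}
\end{equation}
Here $\rho,\bu,\te$ are the density, velocity and temperature, $D(\bu)$ is
the symmetric part of $\nabla\bu$, and $P=R\rho\te$. The constants $R$ and
$c_v$ are positive, and $\gamma=1+R/c_v$ is the adiabatic exponent.

For constant $\mu,\xi,\ka$, global smooth solutions exist near equilibrium
\cite{MN}, and for large data in one dimension \cite{KS}. The
one-dimensional theory extends to spherically symmetric flows as long as
the center is removed from the domain, see Jiang \cite{Ji}. The center is a
real obstacle. The symmetric weak solutions of Hoff-Jenssen \cite{HJ} may
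have a vacuum region around it, and Merle-Rapha\"el-Rodnianski-Szeftel
\cite{MRRS} showed that smooth barotropic flows in three dimensions can
implode there.

When the viscosities depend on the density and $\xi=2(\rho\mu'-\mu)$, the
viscous force can be combined with the continuity equation. This was
observed in one dimension by Kanel' \cite{Ka} and in general by
Bresch-Desjardins \cite{BD1}. It leads to an effective velocity, whose
kinetic energy is the main part of the BD entropy. Li-Li-Xin \cite{LLX}
used this structure to control the density of one-dimensional barotropic
flows, and proved that vacuum states of entropy weak solutions disappear in
finite time. The same structure keeps one-dimensional strong solutions away
from vacuum \cite{MV2,Ha,BH}, and gives multi-dimensional weak solutions
\cite{MV1,GJX,VY,LX}.

Recently the center has been included in the regularity theory for large
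symmetric barotropic flows with such viscosities. Huang-Meng-Zhang
\cite{HMZ} obtained global classical solutions for the two-dimensional
Saint-Venant system and for a range of sublinear viscosities in two and
three dimensions. Chen-Zhang-Zhu \cite{CZZ1} treated viscosity proportional
to the density with far field vacuum, with $1<\gamma<3$ in three
dimensions. Other viscosity laws and the vanishing of vacuum are studied in
\cite{CZZ2,HL,LL}. Gu-Huang \cite{GH} went beyond the barotropic case by
allowing an entropy which is transported by the flow. None of these models
contains heat conduction or viscous heating.

For the full system \eqref{ns} much less is known. Bresch-Desjardins
\cite{BD2} studied weak solutions when the pressure contains an additional
cold part, singular at vacuum, and $\ka$ is comparable to
$(1+\rho)(1+\te^a)$ with $a\ge2$. Lei-Song \cite{LS} obtained large strong
solutions in two dimensions for a different model, with constant shear
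viscosity and density-dependent bulk viscosity. To our knowledge, global
regularity of large symmetric solutions of \eqref{ns} with BD viscosities,
in a domain containing the center, has remained open in both two and three
dimensions. There are two difficulties. The effective velocity is driven by
$\nabla\te$, so that even the BD entropy estimate does not follow from the
physical bounds. In turn, $\te$ is driven by the viscous heating, which is
at best integrable.

We solve this problem for $\mu$ proportional to $\rho$ and
$\ka\sim\te^\beta$ with $\beta>1$. The starting point is the identity
behind the BD entropy in \cite[Section 3]{LLX}. In suitable units it reads
\[
\dot w+\te(w-u)=-\te_r,\qquad w=u+\rho_r/\rho,
\]
where $u$ is the radial velocity and the dot is the material derivative. As
in \cite{Ha} and in the barotropic works above, we aim at a pointwise bound
for $w$. The term $\te_r$ is handled in three steps. First, we show that
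the viscous heating is integrable even against the weight $r^{1-n}$.
Second, we use the temperature equation to write $\te_r$ as a material
derivative plus errors, just as the continuity equation turns the viscous
force into a material derivative. The main error is quadratic in $\te_r$
and has a sign, and this already rules out concentration of mass at the
center. Third, we bound the quadratic error by a functional in the spirit
of Zelenyak \cite{Ze} and Matano \cite{Ma}. It counts the crossings of the
heat content, as a function of the mass, with straight lines. This step
uses no lower bound of the density.

Section 2 contains the statement of the result. The three steps are carried
out in Sections 3 and 4. In Section 5 the estimates are closed and the
theorem is proved.

\section{Main results}

Let $\Om$ be the unit ball of $\mathbb R^n$, $n=2,3$. We take
\begin{equation}\label{coef}
\mu=\bar\mu\rho,\qquad \xi=0,\qquad \ka=\ka_0+\ka_1\te^\beta,
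\end{equation}
with constants $\bar\mu>0$, $\ka_0\ge0$, $\ka_1>0$. The initial and
boundary conditions are
\begin{equation}\label{ibc}
(\rho,\bu,\te)|_{t=0}=(\rho_0,\bu_0,\te_0),\qquad
\bu=0,\quad\partial_\nu\te=0\quad\text{on }\partial\Om .
\end{equation}
The data are spherically symmetric: $\rho_0$ and $\te_0$ depend only on
$r=|x|$, and $\bu_0=u_0(r)x/r$. For some $\alpha\in(0,1)$ they satisfy
\begin{equation}\label{data}
\begin{cases}
\rho_0\in C^{1+\alpha}(\bar\Om),\quad \bu_0,\te_0\in C^{2+\alpha}(\bar\Om),
\quad \rho_0>0,\ \te_0>0\ \text{ in }\bar\Om,\\
\bu_0=0,\quad\partial_\nu\te_0=0,\quad
\dv(2\bar\mu\rho_0D(\bu_0))=\nabla(R\rho_0\te_0)\ \text{ on }\partial\Om .
\end{cases}
\end{equation}
The second line consists of the usual compatibility conditions.

\begin{definition}[classical solutions]
A solution of \eqref{ns}, \eqref{ibc} is classical on $[0,T]$ if $\rho$ and
$\te$ are positive on $\bar\Om\times[0,T]$ and
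\[
\rho,\nabla\rho,\rho_t\in C^{\alpha,\alpha/2}(\bar\Om\times[0,T]),\qquad
\bu,\te\in C^{2+\alpha,1+\alpha/2}(\bar\Om\times[0,T]).
\]
It is global if this holds for every $T>0$.
\end{definition}

\begin{theorem}[\textbf{Global regularity}]\label{main}
Let $n=2$ or $3$, let $R,c_v>0$, and assume \eqref{coef} with
\[
\beta>1 .
\]
For all spherically symmetric data satisfying \eqref{data}, the problem
\eqref{ns}, \eqref{ibc} has a unique global classical solution, and this
solution is spherically symmetric. In particular, for each $T>0$ there is a
constant $C(T)$ such that
\[
C(T)^{-1}\le\rho,\ \te\le C(T),\qquad
|\bu|+|\nabla\rho|+|\nabla\bu|+|\nabla\te|\le C(T)
\quad\text{on }\bar\Om\times[0,T].
\]
\end{theorem}

\begin{remark}
There is no smallness condition on the data or on the coefficients. All
$\gamma>1$ are allowed, also in three dimensions, and the pressure is
exactly that of the ideal gas. The range $\beta>1$ contains the
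conductivity of a plasma $(\beta=5/2)$, radiative conductivity $(\beta=3)$,
and the range $\beta\ge2$ of the weak solution theory in \cite{Fe}.
\end{remark}

\begin{remark}
The theorem does not cover $0\le\beta\le1$ or data with vacuum. Its bounds
depend on $T$, and we make no claim on the large time behavior.
\end{remark}

\section{Estimates with singular weights at the center}

We use the classical local theory in H\"older spaces, which follows by
linearization and Schauder estimates (see \cite{Na,Ta}, and \cite[Ch.\
IV]{LSU} for the linear Dirichlet and Neumann problems). Under \eqref{data}
there is a unique classical solution on a time interval whose length
depends only on the norms in \eqref{data} and on $\min\rho_0$, $\min\te_0$.
It is symmetric by uniqueness.

Let $T^*$ be the maximal existence time. From now on we assume that
$T^*<\infty$, and we work on $[0,T]$ with $T<T^*$. Positive constants $c,C$
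may depend on the data, the coefficients and $T^*$, but not on $T$. The
dependence on an integrability exponent is shown by a subscript.

Rescaling $t,\bu,\te,\rho$ changes only the values of $c_v,\ka_0,\ka_1$, so
we may assume that $2\bar\mu=R=1$ and $\int_0^1\rho_0r^{n-1}dr=1$. Write
\begin{gather*}
\dot g=g_t+ug_r,\qquad \dv\bu=u_r+(n-1)\frac ur,\qquad
|\nabla\bu|^2=u_r^2+(n-1)\frac{u^2}{r^2},\\
\Phi=|\nabla\bu|^2-\te\dv\bu .
\end{gather*}
Then \eqref{ns} becomes
\begin{align}
\dot\rho+\rho\dv\bu&=0,\label{e1}\\
\rho\dot u+(\rho\te)_r&=\rho(\dv\bu)_r+\rho_ru_r,\label{e2}\\
c_v\rho\dot\te&=r^{1-n}(r^{n-1}\ka\te_r)_r+\rho\Phi.\label{e3}
\end{align}
The Lagrangian mass coordinate
\[
m=\int_0^r\rho(s,t)s^{n-1}ds\in[0,1]
\]
satisfies $\dot m=0$. Thus the dot is the time derivative at fixed $m$,
while the subscript $t$ always means the time derivative at fixed $r$. We
regard functions as depending on $(r,t)$ or on $(m,t)$ as convenient.
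Integrals without limits are over $(0,1)$, and $\|\cdot\|_q$ is the norm of
$L^q(dm)$, where $dm=\rho r^{n-1}dr$. For $\delta\in\{1,n-1\}$ set
\[
Y_\delta(t)=\int r^{-\delta}dm,\qquad
h_\delta(t)=\int(|\nabla\bu|^2+\te^2)r^{-\delta}dm,\qquad
H=\int_0^Th_1\,dt .
\]
These quantities are finite, and $\int|\Phi|r^{-\delta}dm\le Ch_\delta$.

\subsection{Basic estimates}

For test functions $\varphi$ vanishing at $r=1$, \eqref{e2} gives
\begin{equation}\label{weak}
\int\dot u\varphi\,dm+\int\Big(u_r\varphi_r+(n-1)\frac{u\varphi}{r^2}\Big)dm
=\int\te\Big(\varphi_r+(n-1)\frac\varphi r\Big)dm .
\end{equation}
In each use below $r^{n-1}\varphi\to0$ as $r\to0$, so there is no boundary
term at the center.

\begin{lemma}\label{basic}
There are $\te_*,r_*>0$, independent of $T$, such that
\begin{equation}\label{b1}
\int(u^2+\te)dm+Y_1\le C,\qquad \te\ge\te_*,\qquad
r\ge r_*\ \text{ wherever } m\ge\tfrac12 .
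\end{equation}
\end{lemma}

\begin{proof}
The energy $\int(u^2/2+c_v\te)dm$ is conserved. The entropy
$\int(c_v\log\te-\log\rho)dm$ does not decrease. Hence
$\int\log\rho\,dm\le C$.

Since $|\nabla\bu|^2\ge(\dv\bu)^2/n$, we have $\Phi\ge-n\te^2/4$. By the
comparison principle, $\te$ stays above the solution of
$c_v\vartheta'=-n\vartheta^2/4$, $\vartheta(0)=\min\te_0$. This gives
$\te_*$.

Now take $\varphi=1-r$ in \eqref{weak}. The material derivatives of
$\log\rho$ and $1/r$ are $-\dv\bu$ and $-u/r^2$, so
\[
\frac d{dt}\int\Big(\frac{n-1}r-\log\rho-(1-r)u\Big)dm
+(n-1)\int\frac\te r\,dm=\int(u^2+n\te)dm .
\]
Therefore $Y_1\le C$. The last assertion follows from $m\le rY_1$.
\end{proof}

Set $K(\te)=\int_0^\te\ka(s)ds$. Since $\te\ge\te_*$, we have
\begin{equation}\label{kap}
c\te^\beta\le\ka\le C\te^\beta,\qquad
c\te^{\beta+1}\le K\le C\te^{\beta+1},\qquad
0\le\ka'/\ka\le\beta/\te .
\end{equation}

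The second inequality of the next lemma is of the type introduced in
\cite{MV1}.

\begin{lemma}
For $\delta\in\{1,n-1\}$, $q\ge2$ and $t\le T$,
\begin{gather}
\int_0^th_\delta\,ds\le C+C\int_0^t\!\!\int
\big(\te^2r^{-\delta}+|u|^3r^{-\delta-1}\big)dm\,ds,\label{v1}\\
\frac1q\frac d{dt}\|u\|_q^q+\frac12\int\frac{|u|^q}{r^2}dm
\le q\int\te^2|u|^{q-2}dm.\label{v2}
\end{gather}
\end{lemma}

\begin{proof}
The choice $\varphi=ur^{-\delta}$ in \eqref{weak} gives
\begin{multline*}
\frac12\frac d{dt}\int u^2r^{-\delta}dm
+\int\Big(u_r^2-\delta u_r\frac ur+(n-1)\frac{u^2}{r^2}\Big)r^{-\delta}dm\\
=\int\te\Big(\dv\bu-\delta\frac ur\Big)r^{-\delta}dm
-\frac\delta2\int u^3r^{-\delta-1}dm .
\end{multline*}
The quadratic form on the left is positive definite because
$\delta^2<4(n-1)$. Young's inequality then gives \eqref{v1}. For
\eqref{v2}, take $\varphi=|u|^{q-2}u$ and use
$2\te u_r\le\te^2+u_r^2$ and $2\te u/r\le\te^2+u^2/r^2$.
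\end{proof}

\subsection{Estimates of the temperature}

Introduce the heat content, the heat source and the heat flux of a material
ball,
\[
\La=\int_0^m\te\,dm',\qquad S=\int_0^m\Phi\,dm',\qquad J=r^{n-1}\ka\te_r .
\]
The flux vanishes at $m=0$ and $m=1$, and integration of \eqref{e3} gives
\begin{equation}\label{flux}
c_v\dot\La=J+S .
\end{equation}
Since $\beta>1$, we can fix a number $\sigma$ with
\[
\max\{2,\beta\}<\sigma<\beta+1 .
\]

\begin{lemma}\label{temp}
There is a function $f(t)\ge1$ such that
\begin{equation}\label{t1}
\te^\sigma(r,t)\le Cf(t)\log\frac er,\qquad \int_0^Tf\,dt\le C(1+H).
\end{equation}
Moreover, for $\delta\in\{1,n-1\}$ and $t\le T$,
\begin{equation}\label{t2}
\int_0^t\!\!\int\te^{\beta+1}r^{-\delta}dm\,ds\le
C+C\int_0^t\Big((f+h_1)Y_\delta+(h_1Y_\delta h_\delta)^{1/2}\Big)ds .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1. An identity.} Let $K_1(t)=K(\te(1,t))$, and let $\zeta(r,t)$
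be Lipschitz and nondecreasing in $r$, with $\zeta(0,t)=0$. By
\eqref{flux},
\[
\partial_rK=r^{1-n}(c_v\La_t-S)+c_v\rho\te u .
\]
Multiplying by $\zeta$ and integrating by parts, we find
\begin{equation}\label{id}
\int K\zeta_r\,dr+c_v\frac d{dt}\int\zeta\La r^{1-n}dr
=K_1\zeta(1,t)+c_v\int\zeta_t\La r^{1-n}dr+\mathcal R,
\end{equation}
where $\mathcal R=\int\zeta(r^{1-n}S-c_v\rho\te u)dr$. For $n=2,3$ we have
$\int_r^1s^{1-n}ds\le1/r$ and $r^{1-n}\le r^{-2}$. Hence
\begin{equation}\label{rem}
|\mathcal R|\le C\zeta(1,t)\int\Big(|\Phi|+\te\frac{|u|}r\Big)\frac{dm}r
\le C\zeta(1,t)h_1 .
\end{equation}
In the same way, using $Y_1\le C$,
\begin{equation}\label{lam}
\sup_r\frac\La r+\int\La r^{1-n}dr\le2\int\frac\te r\,dm\le Ch_1^{1/2}.
\end{equation}

\emph{Step 2. Proof of \eqref{t1}.} Take $\zeta=(2m-1)_+$. It is supported
in $r\ge r_*$, and $\zeta_t=-u\zeta_r$. By \eqref{b1}, both integrals
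containing $\La$ in \eqref{id} are bounded. Also
$\int K\zeta_rdr\le C\sup_{r\ge r_*}\te^\beta$. Therefore
\begin{equation}\label{k1}
\int_0^TK_1dt\le C(1+H)+C\int_0^T\sup_{r\ge r_*}\te^\beta\,dt .
\end{equation}

Next we use a bounded multiplier, as in the theory of equations with $L^1$
data \cite{BG}. Define
\[
g(\te)=\int_{\te_*}^\te\Big(1-(\te_*/s)^{\beta+1-\sigma}\Big)ds,\qquad
\phi(r)=1+\int_r^1s^{1-n}ds .
\]
Then $0\le g'\le1$, $g''\ka\ge c\te^{\sigma-2}$ and
$r^{2-n}\le\phi\le1/r$. Multiplying \eqref{e3} by $g'(\te)\phi r^{n-1}$ gives
\[
c_v\frac d{dt}\int g\phi\,dm+\int g''\ka\te_r^2\phi r^{n-1}dr
=\int g'\ka\te_r\,dr+\int\big(g'\Phi\phi-c_vgur^{1-n}\big)dm .
\]
The right side is at most $K_1+Ch_1$. So the function
\[
f=1+K_1+\int|(\te^{\sigma/2})_r|^2\,r\,dr
\]
satisfies $\int_0^Tf\,dt\le C(1+H)+C\int_0^TK_1dt$. Integrating
$(\te^{\sigma/2})_r$ from $r$ to $1$ and using the Cauchy-Schwarz
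inequality, we get the pointwise bound in \eqref{t1}. Inserting it in
\eqref{k1} yields
\[
\int_0^Tf\,dt\le C(1+H)+C\int_0^Tf^{\beta/\sigma}dt .
\]
The last term is absorbed because $\beta<\sigma$.

\emph{Step 3. Proof of \eqref{t2}.} Take $\zeta=\int_0^mr^{-\delta}dm'$.
Then $\zeta(1,t)=Y_\delta$ and
\[
\zeta_t=-\rho ur^{n-1-\delta}-\delta\int_0^mur^{-\delta-1}dm' .
\]
By \eqref{lam},
\[
\int|\zeta_t|\La r^{1-n}dr\le Ch_1^{1/2}\int|u|r^{-\delta-1}dm
\le C(h_1Y_\delta h_\delta)^{1/2}.
\]
Integrate \eqref{id} in time and use \eqref{rem}, $K_1\le f$ and
$\zeta\La\ge0$.
\end{proof}

\subsection{The weighted bound of the viscous heating}

\begin{proposition}\label{weighted}
Let $a=\frac12+\frac1\sigma<1$. Then
\begin{equation}\label{w1}
\sup_{[0,T]}Y_{n-1}+\int_0^Th_{n-1}\,dt\le C,
\end{equation}
and, with $C$ independent of $q\ge2$,
\begin{equation}\label{w2}
\int_0^T\|\te\|_q^2\,dt\le Cq^{2/\sigma},\qquad
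\sup_{[0,T]}\|u\|_q\le Cq^a .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1. The weight $1/r$.} By \eqref{t2} with $\delta=1$, \eqref{t1}
and $Y_1\le C$, we have $\int_0^T\!\int\te^{\beta+1}r^{-1}dm\,dt\le
C(1+H)$. H\"older's inequality gives
\[
\int_0^T\!\!\int\frac{\te^2}r\,dm\,dt\le C(1+H)^{2/(\beta+1)}.
\]
In \eqref{v2} with $q=3$ we use $3\te^2|u|\le\frac14|u|^3r^{-2}+Cr\te^3$.
By \eqref{b1} and \eqref{t1},
$\int r\te^3dm\le C\sup_r(r\te^2)\le Cf^{2/\sigma}$. Hence
\[
\int_0^T\!\!\int\frac{|u|^3}{r^2}dm\,dt\le C(1+H)^{2/\sigma}.
\]
Both exponents are less than one. Thus \eqref{v1} with $\delta=1$ gives
$H\le C$, and then $\int_0^Tf\,dt\le C$. This proves \eqref{w1} for $n=2$.

\emph{Step 2. Proof of \eqref{w2}.} The bound $Y_1\le C$ says that
$\log(e/r)$ is exponentially integrable with respect to $dm$. So
$\|\log(e/r)\|_q\le Cq$, and \eqref{t1} gives
$\|\te\|_q\le C(qf)^{1/\sigma}$. This proves the first estimate. The second
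follows from it, since \eqref{v2} implies
$\frac d{dt}\|u\|_q^2\le2q\|\te\|_q^2$.

\emph{Step 3. The weight $1/r^2$ for $n=3$.} By \eqref{v2} with $q=4$ and
\eqref{w2}, $\int_0^T\!\int u^4r^{-2}dm\,dt\le C$. In \eqref{v1} with
$\delta=2$ we use
\[
|u|^3r^{-3}\le\eta u^2r^{-4}+\eta^{-1}u^4r^{-2},\qquad
\te^2\le C\te^{\beta+1},
\]
with $\eta$ small. With \eqref{t2} and Young's inequality we obtain
\[
\int_0^th_2\,ds\le C+C\int_0^t(f+h_1)Y_2\,ds .
\]
Moreover $Y_2'=-2\int ur^{-3}dm\le Y_2+h_2$. Since $f+h_1$ is bounded in
$L^1(0,T)$, Gronwall's lemma gives \eqref{w1}.
\end{proof}

\section{The effective velocity of a heat-conducting gas}

\subsection{The thermal correction and a one-sided bound}

Put
\[
b=\rho_r/\rho,\qquad w=u+b .
\]
Differentiating \eqref{e1} gives $\dot b=-(\dv\bu)_r-bu_r$. Adding
\eqref{e2} divided by $\rho$, we obtain the BD identity
\begin{equation}\label{bd}
\dot w+\te(w-u)=-\te_r .
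\end{equation}
To remove $\te_r$, let $\Theta=\int_{\te_*}^\te ds/\ka(s)$. Since
$\beta>1$, we have $0\le\Theta\le C$. Dividing \eqref{e3} by $\ka$ gives
\[
c_v\rho\dot\Theta=r^{1-n}(r^{n-1}\te_r)_r+\frac{\ka'}\ka\te_r^2
+\frac{\rho\Phi}\ka .
\]
Define
\[
z=c_vr^{1-n}\int_0^m\Theta\,dm',\qquad
Q=\int_0^r\frac{\ka'}\ka\te_r^2\,s^{n-1}ds,\qquad
E=r^{1-n}\int_0^m\frac\Phi\ka\,dm' .
\]
Integration over a material ball shows that
$\dot z=\te_r+r^{1-n}Q+E-(n-1)zu/r$. Thus the corrected effective velocity
$W=w+z$ satisfies
\begin{equation}\label{W}
\dot W+\te W=\te(u+z)+r^{1-n}Q+E-(n-1)\frac{zu}r .
\end{equation}
By \eqref{kap} and \eqref{w1},
\begin{equation}\label{zE}
Q\ge0,\qquad 0\le z\le Cmr^{1-n}\le CY_{n-1}\le C,\qquad |E|\le Ch_{n-1}.
\end{equation}

In the next statement $r(m)$ is the radius of the ball of mass $m$ at a
given time.

\begin{proposition}[\textbf{No concentration of mass}]\label{mass}
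We have
\begin{equation}\label{m1}
m\le Cr^n,\qquad z\le Cr .
\end{equation}
Moreover, for $q\ge2$ and $0<m_1\le m\le1$,
\begin{equation}\label{m2}
m_1\,r(m_1)^{1-n}\le C_q\,m_1^{-2/q}\,m\,r(m)^{1-n}.
\end{equation}
\end{proposition}

\begin{proof}
Write $g_-=\max\{-g,0\}$. Since $Q,z\ge0$, integration of \eqref{W} along a
particle path gives
\[
W_-(t)\le W_-(0)+\int_0^t\big(\te|u|+|E|+(n-1)z|u|/r\big)ds .
\]
As $b_-\le W_-+z+|u|$, it follows from \eqref{w1}, \eqref{w2} and
\eqref{zE} that
\begin{equation}\label{bminus}
\sup_{[0,T]}\|b_-\|_q\le C_q+C\int_0^T\|zu/r\|_q\,dt .
\end{equation}
Integrating $(\rho r^n)_r$ gives $\rho r^n=nm+\int_0^mb\,r\,dm'$. By
H\"older's inequality,
\begin{equation}\label{logm}
\partial_r\log\frac m{r^n}=\frac1{mr}\int_0^mb\,r\,dm'
\ge-m^{-1/q}\|b_-\|_q .
\end{equation}

First take $q=n+\frac12$. Considering separately the cases
$|u|^{q-2}\le r^{-1/2}$ and $|u|^{q-2}>r^{-1/2}$, we see that
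\[
|u/r|^q\le u^2r^{-n-1}+|u|^{q(2q-3)} .
\]
So the right side of \eqref{bminus} is bounded, by \eqref{w1}, \eqref{w2}
and $z\le C$. Then \eqref{logm} gives
$\partial_r(m/r^n)^{1/q}\ge-Cr^{-n/q}$. Since $q>n$, integration from $r$
to $1$ yields $m\le Cr^n$. By \eqref{zE}, also $z\le Cr$.

Now \eqref{bminus} gives $\|b_-\|_q\le C_q$ for every $q\ge2$, where we may
assume $C_q\ge1$. Put $\ell=m_1^{1/q}/C_q$. By \eqref{logm}, $mr^{1-n}$ is
nondecreasing in $r$ for $r(m_1)\le r\le\ell$. This proves \eqref{m2} if
$r(m)\le\ell$. If $r(m)>\ell$, then
\[
m_1r(m_1)^{1-n}\le m\ell^{1-n}.
\]
This is obvious when $r(m_1)\ge\ell$, and follows from the monotonicity
when $r(m_1)<\ell$. Since $\ell^{1-n}\le\ell^{-2}$ and $r(m)\le1$, we again
obtain \eqref{m2}.
\end{proof}

\subsection{A Lyapunov functional for the quadratic error}

To bound $W$ from above we need to estimate
\[
I(m_0)=\int_0^T(r^{1-n}Q)(m_0,t)\,dt
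\]
uniformly in $m_0\in(0,1]$. Lemma \ref{temp} falls short of this by one
power of $r$.

To recover that power, note that $J=\rho r^{2n-2}\ka\La_{mm}$. So
\eqref{flux} is a scalar parabolic equation for $\La$, and without the
source $S$ every affine function of $m$ solves it. By Sturm's principle,
diffusion creates no new crossings of $\La$ with a straight line, whatever
the diffusion coefficient is. The functional below averages the number of
downward crossings over lines which pass near the origin. We verify its
properties by direct computation.

\begin{proposition}\label{lyap}
Let $m_0\in(0,1]$ and $A\ge1$ satisfy $\La(m_0,t)\le Am_0$ on $[0,T]$. Put
$\pi(m)=\min\{1,m_0/m\}$. There is a function $\cL\in C^1[0,T]$ such that
\begin{gather}
0\le\cL\le CAm_0\log(e/m_0),\label{L1}\\
c_v\cL'+c\,Q(m_0,t)\le CA\int|\Phi|\,\pi\,dm .\label{L2}
\end{gather}
The constants do not depend on $m_0$ or $A$.
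\end{proposition}

\begin{proof}
\emph{Step 1. Definition and size.} Fix a smooth function $\chi$ with
$0\le\chi\le1$, equal to one on $[-1,1]$ and to zero outside $[-2,2]$. For
$k\ge\te_*$ let
\[
\psi=\frac{\La(m,t)-km}{m_0(A+k)},\qquad
\cL(t)=\int_0^1\!\!\int_{\te(m,t)}^\infty
k^{-1-\beta}(k-\te)\,\chi(\psi)\,dk\,dm .
\]
If $m\le m_0$, then $-km_0\le\La-km\le Am_0$. Hence
\begin{equation}\label{inner}
\chi(\psi)=1,\qquad\chi'(\psi)=0\qquad\text{for }m\le m_0 .
\end{equation}
We claim that
\begin{equation}\label{ker}
\int_{\te_*}^\infty k^{-\beta}\chi(\psi)\,dk\le CA\pi(m).
\end{equation}
The integral is always bounded, since $\beta>1$. On the support of
$\chi(\psi)$ we have $|\La/(mk)-1|\le\eta$, where
$\eta=2(1+\te_*^{-1})Am_0/m$. If $\eta\le\frac12$, this confines $\log k$
to an interval of length at most $C\eta$. So the integral is at most
$C\min\{1,\eta\}$, which proves \eqref{ker}. Integration in $m$ gives
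\eqref{L1}.

\emph{Step 2. The time derivative.} Since $\La_m=\te$, the derivative of
$(k-\te)\chi(\psi)$ in time, at fixed $m$ and $k$, equals
$-\partial_m(\chi(\psi)\dot\La)$. By \eqref{flux},
\[
c_v\cL'=-\int_0^1\!\!\int_\te^\infty k^{-1-\beta}
\partial_m\big(\chi(\psi)J\big)dk\,dm
-\int_0^1\!\!\int_\te^\infty k^{-1-\beta}
\partial_m\big(\chi(\psi)S\big)dk\,dm=:I_1+I_2 .
\]
In $I_1$ we move $\partial_m$ outside the inner integral. The total
derivative integrates to zero, because $J$ vanishes at both ends. There
remains the contribution of the lower limit $k=\te$:
\[
I_1=-\int\te^{-1-\beta}\chi(\psi)|_{k=\te}\,J\te_m\,dm
=-\int\te^{-1-\beta}\chi(\psi)|_{k=\te}\,\ka\te_r^2r^{n-1}dr .
\]
By \eqref{inner} and \eqref{kap}, $I_1\le-cQ(m_0,t)$.

\emph{Step 3. The source.} We have
\[
I_2=-\int\Phi\int_\te^\infty k^{-1-\beta}\chi(\psi)\,dk\,dm+\int SB\,dm,
\qquad
B=\int_\te^\infty\frac{k^{-1-\beta}(k-\te)}{m_0(A+k)}\chi'(\psi)\,dk .
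\]
By \eqref{ker}, the first term is at most $CA\int|\Phi|\pi\,dm$. By
\eqref{inner}, $B=0$ for $m\le m_0$. For $m>m_0$ we integrate by parts in
$k$, using
\[
\psi_k=-\frac{\La+Am}{m_0(A+k)^2}.
\]
The boundary term vanishes at $k=\te$, and also at infinity since
$\beta>1$. Thus
\[
B=\frac1{\La+Am}\int_\te^\infty\chi(\psi)\,
\partial_k\big[k^{-1-\beta}(k-\te)(A+k)\big]dk .
\]
For $k\ge\te\ge\te_*$ the derivative of the bracket is bounded by
$CAk^{-\beta}$. Hence \eqref{ker} gives $|B|\le CAm_0m^{-2}$. By Fubini's
theorem,
\[
\int|SB|\,dm\le CA\int|\Phi(m')|\int_{\max\{m',m_0\}}^1\frac{m_0}{m^2}dm\,dm'
\le CA\int|\Phi|\pi\,dm .
\]
This proves \eqref{L2}.
\end{proof}

We write $\|\cdot\|_{p,T}$ for the norm of $L^p(dm\,dt)$ on
$(0,1)\times(0,T)$.

\begin{corollary}\label{Ibound}
Let $2/p+1/q\le1/12$, and put $N=1+\sup_{[0,T]}\|\te\|_q$. Then, for all
$m_0\in(0,1]$,
\begin{equation}\label{Ib}
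I(m_0)\le C_{p,q}\,N\min\Big\{m_0^{-3/q},\
(1+\|\Phi\|_{p/2,T})\,m_0^{1/4}\Big\}.
\end{equation}
\end{corollary}

\begin{proof}
By H\"older's inequality, Proposition \ref{lyap} applies with
$A=Nm_0^{-1/q}$.

For the first bound we multiply \eqref{L2} by
\[
\omega(t)=\frac2{m_0}\int_{m_0/2}^{m_0}r^{1-n}dm,\qquad
r(m_0)^{1-n}\le\omega\le r(m_0/2)^{1-n}.
\]
By \eqref{m1} and \eqref{w2},
\[
\omega\le Cm_0^{-1+1/n},\qquad
|\omega'|\le Cm_0^{-2}\int_{m_0/2}^{m_0}|u|\,dm\le C_qm_0^{-1-1/q}.
\]
Furthermore
\[
\omega\,\pi(m)\le C_qm_0^{-2/q}r(m)^{1-n}.
\]
This is clear for $m\le m_0/2$. For $m\ge m_0/2$ it follows from \eqref{m2}
with $m_1=m_0/2$. Integrating in time and using \eqref{L1} and \eqref{w1},
we get
\begin{align*}
c\,I(m_0)&\le c_v\omega(0)\cL(0)+c_v\int_0^T|\omega'|\cL\,dt
+C_qAm_0^{-2/q}\int_0^Th_{n-1}dt\\
&\le C_qAm_0^{-2/q}=C_qNm_0^{-3/q}.
\end{align*}

For the second bound we integrate \eqref{L2} without a weight. We have
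$\|\pi\|_{p/(p-2)}\le C_pm_0^{1-2/p}$, and $r(m_0)^{1-n}\le Cm_0^{-1+1/n}$
by \eqref{m1}. Therefore
\[
I(m_0)\le C_pA(1+\|\Phi\|_{p/2,T})\,m_0^{1/n-2/p}.
\]
It remains to note that $1/n-2/p-1/q\ge1/4$.
\end{proof}

\section{Absence of vacuum and of blow-up}

\subsection{The bound of the effective velocity}

Set
\[
X=1+\sup_{\bar\Om\times[0,T]}(|u|+|b|),
\]
which is finite since $T<T^*$. We shall bound $X$ by a power of $X$ less
than one.

Two standard facts on the heat equation are needed. Let $y$ vanish on
$\partial\Om$, with $y(0)=y_0\in C^1(\bar\Om)$, and let $L^p$ stand for
$L^p(\Om\times(0,T))$.
\begin{itemize}
\item[(H1)] Let $1<p<\infty$. There is $\lambda_p\ge1$ such that, if
$\lambda\ge\lambda_p$ and $y_t-\Delta y+\lambda^2y=\dv F+G$, then
\[
\|\nabla y\|_{L^p}\le C_p\big(\|F\|_{L^p}+\lambda^{-1}\|G\|_{L^p}
+\|y_0\|_{C^1}\big),
\]
with $C_p$ independent of $\lambda$. See \cite{DK}; one reduces to $y_0=0$
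by subtracting $e^{-\lambda^2t}y_0$.
\item[(H2)] If $p>2(n+2)$ and $y_t-\Delta y=\dv F+G$, then
\[
\sup_{[0,T]}\|y\|_{C^{1/2}(\bar\Om)}\le
C_p\big(\|F\|_{L^p}+\|G\|_{L^p}+\|y_0\|_{C^1}\big).
\]
This follows from Duhamel's formula, since $e^{t\Delta}\dv$ maps $L^p(\Om)$
to $C^{1/2}(\bar\Om)$ with norm $O(t^{-3/4-n/(2p)})$.
\end{itemize}

\begin{lemma}\label{poly}
Let $q\ge2$ be so large that $p=2(q+\beta)/(\beta+1)>10$. Then
\begin{equation}\label{p1}
\|\nabla\bu\|_{p,T}+\|\te\|_{p,T}\le C_qX,\qquad
\sup_{[0,T]}\|\te\|_q\le C_qX^{p/q}.
\end{equation}
Moreover, with $a<1$ from Proposition \ref{weighted},
\begin{equation}\label{p2}
\sup_{\bar\Om\times[0,T]}|u|\le CX^a .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1. The velocity gradient.} With $\bb=\nabla\log\rho$, equation
\eqref{e2} reads
\begin{equation}\label{uvec}
\bu_t-\Delta\bu=(\bb-\bu)\cdot\nabla\bu-\nabla\te-\te\bb .
\end{equation}
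Let $\varrho=\rho^{1/p}$. Then $|\nabla\varrho|\le X\varrho$, and
$|\varrho_t|\le C\varrho(X^2+|\nabla\bu|)$ by \eqref{e1}. Hence
$y=\varrho\bu$ solves $y_t-\Delta y=\dv F+G$, where
$F=-\bu\otimes\nabla\varrho-\varrho\te\,\mathrm{Id}$ and
\begin{equation}\label{FG}
|F|\le C\varrho(X|u|+\te),\qquad
|G|\le CX\varrho(|\nabla\bu|+\te+X|u|).
\end{equation}
Add $\lambda^2y$ to both sides, with $\lambda=LX$ and $L\ge\lambda_p$. By
\eqref{w2}, $\|y\|_{L^p}\le C_p$. Since
$\varrho|\nabla\bu|\le|\nabla y|+X|y|$, (H1) gives
\[
\|\nabla\bu\|_{p,T}\le
C_p\big(LX+\|\te\|_{p,T}+L^{-1}\|\nabla\bu\|_{p,T}\big).
\]
Choosing $L$ large, depending on $p$, we obtain
\begin{equation}\label{gu}
\|\nabla\bu\|_{p,T}\le C_p(X+\|\te\|_{p,T}).
\end{equation}

\emph{Step 2. The temperature.} By \eqref{b1}, at each time there is a
point with $r\ge r_*$ at which $\te\le C$. Integrating from this point
gives
\[
\te^{q+\beta}(r,t)\le C_q+\frac Cr\int|(\te^{(q+\beta)/2})_r|^2s^{n-1}ds .
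\]
Since $Y_1\le C$, it follows that
\[
\int\te^{q+\beta}dm\le C_q+C_q\int\ka\te^{q-2}\te_r^2r^{n-1}dr .
\]
Multiply \eqref{e3} by $\te^{q-1}r^{n-1}$ and use Young's inequality
$\te^{q-1}|\Phi|\le\eta\te^{q+\beta}+C_{q,\eta}|\Phi|^{p/2}$ with $\eta$
small. Together with \eqref{gu}, this yields
\[
\sup_{[0,T]}\|\te\|_q^q+\|\te\|_{q+\beta,T}^{q+\beta}
\le C_q\big(X^p+\|\te\|_{p,T}^p\big).
\]
As $\beta>1$, we have $p<q+\beta$, so the last term can be absorbed. The
left side is therefore at most $C_qX^p$. With \eqref{gu} this gives
\eqref{p1}.

\emph{Step 3. The velocity.} Fix one admissible $q$. By \eqref{FG},
\eqref{p1} and (H2), $\|y(t)\|_{C^{1/2}}\le CX^2$. Since $|b|\le X$ and the
total mass is one, $ne^{-X}\le\rho\le ne^X$. Consequently
$\|\bu(t)\|_{C^{1/2}}\le e^{CX}$.

Suppose that $U=\max_r|u(r,t)|\ge2$. Then $|u|\ge U/2$ on an $r$-interval
of length at least $e^{-CX}$. After enlarging $C$, the mass of this
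interval is also at least $e^{-CX}$. Applying \eqref{w2} with the exponent
$2X$, we get
\[
U\le2\big(e^{CX}\big)^{1/(2X)}\|u\|_{2X}\le CX^a .\qedhere
\]
\end{proof}

\begin{proposition}[\textbf{Pointwise bounds}]\label{close}
We have $X\le C$ and $c\le\rho\le C$.
\end{proposition}

\begin{proof}
Let $p=2(q+\beta)/(\beta+1)$. As $q\to\infty$, the ratio $p/q$ tends to
$2/(\beta+1)<1$. We can therefore fix $q$ such that
\[
\frac2p+\frac1q\le\frac1{12},\qquad a_1:=\frac{p+24}q<1 .
\]
By \eqref{p1}, $N\le CX^{p/q}$ and $\|\Phi\|_{p/2,T}\le CX^2$. We use the
first bound in \eqref{Ib} if $m_0\ge X^{-8}$, and the second one if
$m_0<X^{-8}$. This gives
\[
\sup_{0<m_0\le1}I(m_0)\le CX^{a_1}.
\]

Now integrate \eqref{W} along a particle path. The integrating factor
$\exp(-\int_s^t\te\,d\tau)$ is at most one, and
$\int_0^t\te\exp(-\int_s^t\te\,d\tau)\,ds\le1$. By \eqref{zE}, \eqref{w1}
and \eqref{m1},
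\[
\sup|W|\le C+C\sup|u|+\sup_{m_0}I(m_0).
\]
Since $b=W-z-u$, the estimate \eqref{p2} yields
\[
X\le C(X^a+X^{a_1}).
\]
Both exponents are less than one, so $X\le C$. The bounds of the density
follow from $ne^{-X}\le\rho\le ne^X$.
\end{proof}

\subsection{Higher regularity and global existence}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $T^*<\infty$. All bounds below are uniform on
$\Om\times(0,T^*)$. We use the linear parabolic theory of
\cite[Chs.\ III, IV]{LSU}.

By Proposition \ref{close} and Lemma \ref{basic}, the functions $\rho$,
$1/\rho$, $\nabla\rho$, $\bu$ and $1/\te$ are bounded. By Lemma \ref{poly},
$\nabla\bu$, $\te$ and $\Phi$ are bounded in $L^p$ for every finite $p$. By
\eqref{e1} so is $\rho_t$. Hence $\rho$ is bounded in $C^{\alpha,\alpha/2}$.

\emph{Step 1. Continuity of the temperature.} For $k\ge\max\te_0$, testing
\eqref{e3} with $(\te-k)_+$ gives
\[
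\sup_t\int_\Om(\te-k)_+^2dx+\iint|\nabla(\te-k)_+|^2dx\,dt
\le C\iint|\Phi|(\te-k)_+dx\,dt .
\]
De Giorgi's iteration shows that $\te$ is bounded. We can then write
\eqref{e3} as
\[
\te_t-\dv\Big(\frac\ka{c_v\rho}\nabla\te\Big)
+\Big(\bu-\frac{\ka\bb}{c_v\rho}\Big)\cdot\nabla\te=\frac\Phi{c_v}.
\]
This equation is uniformly parabolic with bounded coefficients. So $\te$ is
uniformly H\"older continuous up to the boundary.

\emph{Step 2. First derivatives.} The function $K=K(\te)$ satisfies the
Neumann condition and
\begin{equation}\label{Keq}
K_t+\bu\cdot\nabla K-\frac\ka{c_v\rho}\Delta K=\frac{\ka\Phi}{c_v}.
\end{equation}
The leading coefficient is uniformly continuous, so $K$ is bounded in
$W^{2,1}_p$ for all finite $p$. By \eqref{uvec}, the same holds for $\bu$.
Taking $p$ large, we find that $\bu,\te,\nabla\bu,\nabla\te$ are bounded in
$C^{\alpha,\alpha/2}$.

\emph{Step 3. Conclusion.} By \eqref{bd}, the field $\mathbf w=\bu+\bb$
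solves
\[
\mathbf w_t+\bu\cdot\nabla\mathbf w+\te\mathbf w=\te\bu-\nabla\te
\]
along particle paths. The velocity is Lipschitz in $x$, and the
coefficient, the source and the initial value are bounded in $C^\alpha$. So
$\mathbf w$ is bounded in $C^\alpha$ with respect to $x$, and is Lipschitz
along particle paths. Therefore $\bb$ and $\nabla\rho$ are bounded in
$C^{\alpha,\alpha/2}$. The Schauder estimates for \eqref{uvec} and
\eqref{Keq} now bound $\bu$ and $\te$ in $C^{2+\alpha,1+\alpha/2}$.

Thus the solution satisfies \eqref{data} at every time $t<T^*$, with
uniform norms and uniform positive lower bounds for $\rho$ and $\te$. The
local theory extends it beyond $T^*$, which is a contradiction. Hence
$T^*=\infty$. Uniqueness and symmetry are inherited from the local
solution.
\end{proof}

\end{document}
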